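\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.2in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\half}{[\tfrac12]}
\newcommand{\p}[1]{\bigskip\noindent{\bf #1.}}

\title{Generators for the Prym kernel and the fundamental group of the Prym locus}
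\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the kernel of the Prym representation of an unbranched double cover is generated by Dehn twists, squares of Dehn twists, and differences of two disjoint twists. As an application, the normalization of the Prym locus in Siegel space is simply connected. For cyclic covers of odd prime degree $p$ and genus at least $12$, we show that the analogous elements generate a subgroup of finite index, and we compute the quotient away from the prime $2$. Up to a power of $2$, the index is the square of the order of $K_2(\Z[\zeta_p+\zeta_p^{-1}])$. It is greater than $1$ for every $p\geq 11$.
\end{abstract}

\section{Introduction}

Birman and Powell \cite{Birman,Powell} proved that the Torelli group, which is the monodromy kernel for Jacobians, is generated by separating twists and bounding pair maps. This paper treats the corresponding problem for Prym varieties. It concerns three groups:
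\begin{enumerate}\setlength{\itemsep}{0ex}
\item the kernel of the classical Prym representation, attached to an unbranched double cover;
\item the fundamental group of the normalized Prym locus in Siegel space; and
\item the kernel of Looijenga's Prym representation for a cyclic cover of odd prime degree.
\end{enumerate}
For double covers the direct analogue of the Birman--Powell theorem holds. For odd degree it fails in general, by a finite group of arithmetic origin.

\p{The Prym kernel}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, let $p$ be a prime, and let $f:H_1(\Sigma;\Z)\to\Z/p$ be a surjection. Let $\tS\to\Sigma$ be the associated cover and $t$ the deck transformation corresponding to $1$. Put $\zeta=e^{2\pi i/p}$ and $R=\Z[\zeta]$. The quotient $H$ of $H_1(\tS;\Z)$ by its $t$-invariants is an $R$-module, with $t$ acting as $\zeta$. It carries the skew-Hermitian form
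\[ \langle x,y\rangle=\sum_{k\in\Z/p}\hat\imath(x,t^ky)\,\zeta^k ,\]
where $\hat\imath$ is algebraic intersection number. Let $U$ be the isometry group of $H$, and let $\Gamma$ be the stabilizer of $f$ in the mapping class group $\Mod(\Sigma)$. Lifting to $\tS$ defines the \emph{Prym representation} $\Gamma\to U/\langle\zeta\rangle$. We call its kernel $\PP$ the \emph{Prym kernel}.

All curves in this paper are simple and closed. A nonseparating curve $d$ is \emph{dual} if $f$ vanishes on $H_1(\Sigma\setminus d)$. The following elements lie in $\PP$, and we call them \emph{basic}:
\begin{itemize}\setlength{\itemsep}{0ex}
\item[(i)] $T_a^p$, where $f(a)\neq0$;
\item[(ii)] $T_c$, where $c$ is disjoint from a dual curve $d$ (possibly parallel to it) and $[c]\in\Z[d]$;
\item[(iii)] $T_bT_{b'}^{-1}$, where $b$ and $b'$ are disjoint from each other and from a dual curve $d$, and $[b]\equiv\pm[b']$ modulo $\Z[d]$.
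\end{itemize}
They generate a normal subgroup $\NN$ of $\Gamma$. Every power of a Dehn twist or of a bounding pair map that lies in $\PP$ lies in $\NN$ (Lemma~\ref{lem:alltwists}).

\begin{maintheorem}\label{thm:double}
For $p=2$ and $g\geq2$, the Prym kernel $\PP$ is generated by the basic elements.
\end{maintheorem}

\p{The Prym locus}
The Prym variety of an unbranched double cover of a genus $g$ Riemann surface is a principally polarized abelian variety of dimension $g-1$. Let $\ZZ_g$ be the closure, in the Siegel space $\mathfrak h_{g-1}$, of the set of period matrices of these varieties.

\begin{maintheorem}\label{thm:locus}
For $g\geq2$, the normalization of $\ZZ_g$ is simply connected.
\end{maintheorem}

\p{Covers of odd degree}
For $p$ odd, put $r=(p-1)/2$, $F=\Q(\zeta+\zeta^{-1})$ and $\OO=\Z[\zeta+\zeta^{-1}]$. Write $\overline m\in\{0,\dots,p-1\}$ for the residue of $m$ modulo $p$. For $1\leq j\leq r$, let $\theta_j\in\Q^r$ be the vector with coordinates
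\[ \theta_j(l)=\frac{\overline{jl}\,\bigl(p-\overline{jl}\bigr)}{2p}\qquad(1\leq l\leq r).\]
Let $L=\Z^r/\Z(1,\dots,1)$. An integer combination $\sum m_j\theta_j$ lies in $\Z^r$ exactly when $\sum m_jj^2\equiv0\pmod p$. Let $J\subseteq L$ be the image of these combinations, and set $C_p=L/J$. This is a Stickelberger quotient of the kind that Kubert and Lang \cite{KubertLang} used to describe cuspidal divisor classes on $X_1(p)$. Its order is $1,1,1,5,19,584$ for $p=3,5,7,11,13,17$.

\begin{maintheorem}\label{thm:odd}
For $p$ odd and $g\geq12$, the group $\PP/\NN$ is finite and abelian, and
\[ (\PP/\NN)\otimes\Z\half\;\cong\;\bigl(K_2(\OO)\oplus C_p\bigr)\otimes\Z\half.\]
In particular, $[\PP:\NN]=|K_2(\OO)|^2$ up to a power of $2$.
\end{maintheorem}

For example, the odd part of $\PP/\NN$ is $(\Z/5)^2$ when $p=11$ and $(\Z/19)^2$ when $p=13$.

\begin{maintheorem}\label{thm:fails}
For $p\geq11$ and $g\geq12$, we have $\NN\neq\PP$. Thus $\PP$ is not generated by the powers of Dehn twists and of bounding pair maps that it contains.
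\end{maintheorem}

For odd $p$ we do not treat $g<12$, and we do not determine the $2$-primary part of $\PP/\NN$. In particular, for $p=3,5,7$ the index is a power of $2$, and we leave open whether it is $1$.

\p{Prior results}
Looijenga \cite{Looijenga} introduced the Prym representations of abelian covers and determined their images in the cyclic case. Images for nonabelian covers were studied by Grunewald--Larsen--Lubotzky--Malestein \cite{GLLM}, Looijenga \cite{Looijenga2} and Landesman--Litt--Sawin \cite{LLS}. Bader \cite{Bader} found the image of the handlebody group, and Putman--Wieland \cite{PutmanWieland} related these representations to the abelianizations of finite-index subgroups of mapping class groups.

Less is known about kernels, and we know of no earlier explicit generating set for $\PP$ in genus at least $3$. The closest results concern branched covers of the sphere. For double covers, Brendle--Margalit--Putman \cite{BMP} proved that the kernel, the hyperelliptic Torelli group, is generated by symmetric separating twists. This settled Hain's conjecture \cite{Hain} that the components of the hyperelliptic locus of compact type are simply connected. Theorem~\ref{thm:locus} is a Prym counterpart of that statement. For some cyclic covers with few branch points, the kernel was found by Funar--Kohno \cite{FunarKohno} and Dlugie \cite{Dlugie}.

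\p{Approach of the paper}
We compare $\Gamma/\NN$ with the arithmetic group $U/\langle\zeta\rangle$. For $p=2$, the stabilizer of one dual curve surjects onto $\Gamma/\NN$, and this reduces Theorem~\ref{thm:double} to the Birman--Powell theorem.

For odd $p$ we make the comparison one stabilizer at a time, over a simply connected complex of partial bases. This technique rests on Armstrong's theorem \cite{Armstrong}, and was developed for Torelli groups by Putman \cite{PutmanCut} and by Brendle--Margalit--Putman \cite{BMP}. In those papers the two groups being compared are isomorphic. Here they need not be, and we show instead that one is a central extension of the other. We then compute the extension using Hermitian $K$-theory and two index theorems.

\section{Outline of paper}\label{sec:outline}

We first collect some facts about $\NN$, and then state the proposition on which Theorems~\ref{thm:odd} and~\ref{thm:fails} depend. Standard facts about mapping class groups can be found in \cite{Primer}. We put $n=g-1$ and $[u,v]=uvu^{-1}v^{-1}$. For a subsurface $Z$, we write $\Mod(Z)$ for the group of mapping classes of $\Sigma$ supported on $Z$.

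\p{Background}
The lifts of elements of $\Gamma$ form a central extension $\tG$ of $\Gamma$ by $\langle t\rangle$. Their action on $H$ is a homomorphism $\rho:\tG\to U$ with $\rho(t)=\zeta$. So $\ker\rho$ projects isomorphically to $\PP$, and we regard $\PP$ and $\NN$ as subgroups of both $\Gamma$ and $\tG$.

Let $d$ be a dual curve. Then $\tS$ consists of $p$ copies of $\Sigma$ cut along $d$, glued cyclically. Choosing one copy identifies $H$ with $(d^\perp/d)\otimes R$, where $d^\perp\subset H_1(\Sigma;\Z)$. Thus $H$ is the standard hyperbolic module of rank $2n$.

Let $S_d<\Gamma$ be the stabilizer of the oriented curve $d$; it is perfect for $g\geq4$. It lifts to $\tG$ by preserving each copy, and it acts on $H$ through the surjection
\[ S_d\to\Sp(d^\perp/d)=\Sp_{2n}(\Z).\]
Let $I_d$ be the kernel of this map. Basic elements of types (ii) and (iii) lie in $I_d$. One of type (i) lifts to the twist about a $t$-invariant curve, whose class in $H$ is zero. Hence $\NN\subseteq\PP$.

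\begin{theorem}[Looijenga \cite{Looijenga}]\label{thm:looijenga}
For $g\geq3$, the map $\rho:\tG\to U$ is surjective.
\end{theorem}

Looijenga describes the image as the group of isometries whose determinant is an even power of $\zeta$. For $p=2$ this is all of $U=\Sp_{2n}(\Z)$. It is also all of $U$ for $p$ odd. Indeed, the determinant of an isometry is a root of unity in $R$, and it is $1$ modulo $1-\zeta$ because the reduced form is symplectic.

\begin{lemma}\label{lem:Id}
For every dual curve $d$ we have $I_d\subseteq\NN$.
\end{lemma}

\begin{proof}
Cut along $d$ and cap both boundary components, obtaining a closed surface of genus $n$. The kernel of the capping map is generated by the boundary twists and by pushes of the boundary components along simple loops. These give products of basic elements of types (ii) and (iii). By Birman--Powell, the Torelli group of the closed surface is generated by separating twists and bounding pair maps, and these lift to basic elements of the same two types.
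\end{proof}

\p{Trivial handles}
Assume $g\geq3$. A subsurface is \emph{trivial} if $f$ vanishes on its homology, and a \emph{handle} is a one-holed torus. Any collection of disjoint trivial handles is disjoint from some dual curve. By the change of coordinates principle, $\Gamma$ is transitive on ordered collections of $k$ disjoint trivial handles equipped with geometric symplectic bases.

Let $h$ be a trivial handle with complement $Z$, and let $\widehat Z$ be $Z$ capped by a disk. The disk-pushing subgroup $D_h<\Mod(Z)$ is an extension of $\pi_1(\widehat Z)$ by $\langle T_{\partial h}\rangle$. It lies in the Torelli group $\II$ of $\Sigma$, and $f$ induces a surjection $D_h\to\Z/p$.

\begin{lemma}\label{lem:push}
The kernel of $D_h\to\Z/p$ is normally generated by basic elements of types (ii) and (iii) and one element $T_a^pT_{a'}^{-p}$ with $f(a)=f(a')=1$. In particular it lies in $\NN$.
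\end{lemma}

\begin{proof}
Choose standard generators of $\pi_1(\widehat Z)$ so that $f$ is $1$ on one of them, $a$, and $0$ on the others. A generator $\gamma$ lifts to $T_\gamma T_{\gamma'}^{-1}$, where $\gamma$, $\gamma'$ and $\partial h$ bound a pair of pants. For $\gamma\neq a$ this is basic, and so is $T_{\partial h}$. These elements and $(T_aT_{a'}^{-1})^p$ normally generate the kernel.
\end{proof}

The element $T_aT_{a'}^{-1}$ has a lift that acts as $t^{\pm1}$ over the side of $a\cup a'$ containing $h$ and as the identity over the other side. After inverting it if necessary, we call this lift $\delta_h$. It acts by $\zeta$ on the hyperbolic plane in $H$ carried by $h$, and trivially on the orthogonal complement.

\begin{lemma}\label{lem:alltwists}
If a power of a Dehn twist or of a bounding pair map lies in $\PP$, then it lies in $\NN$.
\end{lemma}

\begin{proof}
Let $m$ be the curve or bounding pair, and let $k\neq0$ be the exponent. Suppose first that $f$ takes a value $j\neq0$ on the components of $m$. A power of a twist then lies in $\Gamma$ only if $p\mid k$. A power of a bounding pair map acts on the two nonzero summands of $H\otimes\Q$ carried by the sides of $m$ by scalars with ratio $\zeta^{\pm jk}$, so again $p\mid k$.

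Now suppose that $f$ vanishes on $m$. The element then acts as a product of powers of commuting transvections along the classes of the lifted curves, so these classes are linearly dependent over $R$. The exact sequence of the pair $(\Sigma,m)$, with coefficients in $\Q(\zeta)$ twisted by $f$, shows that some component of $\Sigma\setminus m$ is trivial. Either $m$ is a dual curve, or the Poincar\'e dual of $f$ is carried by the other component, which therefore contains a dual curve. In both cases the element is a power of a basic one.
\end{proof}

\p{The Main Proposition}
The topological content of Theorems~\ref{thm:odd} and~\ref{thm:fails} is the following.

\begin{proposition}\label{prop:main}
For $p$ odd and $g\geq12$, the group $\PP/\NN$ is central in $\Gamma/\NN$.
\end{proposition}

Its proof has two ingredients.
\begin{enumerate}
\item The first is local. On the group obtained by pushing one side of a curve around the surface, the kernel of the Prym representation lies in $\NN$. We prove this in Section~\ref{sec:local}. It implies that an element of $\PP$ supported away from a trivial handle is central modulo $\NN$.
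\item The second is the simple connectivity of the complex of hyperbolic pairs in $H$. It implies that such elements generate $\PP$.
\end{enumerate}
We combine them in Section~\ref{sec:main}, and we compute $\PP/\NN$ in Section~\ref{sec:index}. Double covers need neither ingredient, and we begin with them.

\section{Double covers}\label{sec:double}

In this section $p=2$.

\subsection{Generators}

\begin{lemma}\label{lem:chain}
Let $c_1,\dots,c_{2k+1}$ be a chain of curves with $f(c_i)=0$ for $i\leq2k$ and $f(c_{2k+1})=1$. Let $a$ and $a'$ be the boundary curves of a regular neighborhood. Then
\[ T_aT_{a'}\equiv(T_{c_1}\cdots T_{c_{2k}})^{2k+1}\pmod{\NN}.\]
\end{lemma}

\begin{proof}
Map the braid group $B_{2k+2}$ to $\Mod(\Sigma)$ by $\sigma_i\mapsto T_{c_i}$. By the chain relation, the full twist maps to $T_aT_{a'}$. The full twist of $B_{2k+1}$ maps to the right-hand side. The two full twists differ by a product of conjugates of $\sigma_{2k+1}^2$ by elements of $B_{2k+1}$, and these map to basic elements of type (i).
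\end{proof}

\begin{lemma}\label{lem:onto}
For every dual curve $d$ we have $\Gamma=\NN S_d$.
\end{lemma}

\begin{proof}
Extend $d$ to a chain of length $2g$ that starts with $d$. This gives a map $B_{2g+1}\to\Mod(\Sigma)$. The Artin generators of the pure braid group map to squares of twists about curves meeting $d$ at most once. Each of these lies in $S_d$ or is basic. By A'Campo \cite{ACampo}, their images generate the level $2$ subgroup of $\Sp_{2g}(\Z)$. Also, $S_d$ surjects onto the stabilizer of $f$ in $\Sp_{2g}(\Z/2)$. So it remains to show $\II\subseteq\NN S_d$. For $g=2$, the image of the pure braid group is the whole level $2$ subgroup of $\Mod(\Sigma)$ by the Birman--Hilden theorem, and we are done.

For $g\geq3$, it suffices to show that $\NN$ is transitive on the oriented curves homologous to $d$, all of which are dual. By \cite{PutmanNote}, any two are joined by a sequence of such curves in which consecutive terms are disjoint. After inserting more terms, we need only consider curves $d$ and $d'$ that cobound a subsurface of genus one.

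This subsurface contains a trivial handle $h$. Pushing $h$ along a simple loop that crosses $d'$ once and then $d$ once takes $d$ to $d'$. This push is $T_aT_{a'}^{-1}$, where $a$ and $a'$ bound a neighborhood of a chain $c_1,c_2,c_3$ with $c_1,c_2\subset h$ and $f(c_3)=1$. Since $T_{a'}^2\in\NN$, Lemma~\ref{lem:chain} shows that the push agrees modulo $\NN$ with $(T_{c_1}T_{c_2})^3$. This element fixes $d$, so some element of $\NN$ takes $d$ to $d'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
By Lemma~\ref{lem:onto}, we must show that $\PP\cap S_d\subseteq\NN$. The group $\PP\cap S_d$ is the preimage of $\{\pm I\}\subset\Sp_{2n}(\Z)$. By Lemma~\ref{lem:Id}, it suffices to find one element of $\NN\cap S_d$ mapping to $-I$.

Apply Lemma~\ref{lem:chain} with $k=n$ to a chain in which $c_{2n+1}$ meets $d$ once and the other curves miss $d$. Now $a$ and $a'$ are isotopic and $f(a)=1$, so $T_aT_{a'}$ is basic. Hence $(T_{c_1}\cdots T_{c_{2n}})^{2n+1}$ lies in $\NN$. It acts by $-I$ on $d^\perp/d$.
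\end{proof}

\subsection{The Prym locus}

\begin{proof}[Proof of Theorem~\ref{thm:locus}]
For $g\leq6$ the Prym map is dominant \cite{Beauville}, so $\ZZ_g=\mathfrak h_{g-1}$. Let $g\geq7$, let $\ZZ^\nu$ be the normalization, and let $\TT$ be Teichm\"uller space. The Prym map is generically injective \cite{FriedmanSmith,Kanev}, and $\rho$ is onto $\Sp_{2n}(\Z)$. So the period map $\TT/\PP\to\ZZ^\nu$ is an isomorphism over the complement of a proper analytic subset. Since $\ZZ^\nu$ is normal, it follows that $\PP\to\pi_1(\ZZ^\nu)$ is onto. By Theorem~\ref{thm:double}, it suffices to show that this map kills the $T_a^2$ and the groups $I_d$.

Enlarge $\TT/\PP$ to a normal space by allowing one curve to be pinched, provided that it is dual or has $f\neq0$. The period map extends to this space \cite{Beauville}, and the extension lifts to $\ZZ^\nu$ by normality. This kills $T_a^2$ and $T_d$.

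The elements of $I_d$ are now represented by loops in the stratum where $d$ is pinched. These loops come from the Torelli space of genus $n$ with two marked points. On this stratum the Prym variety is the Jacobian of the genus $n$ curve \cite{Beauville}. As $\ZZ^\nu\to\ZZ_g$ is finite, the map to $\ZZ^\nu$ does not depend on the marked points, so it factors through the Torelli space of genus $n$. By finiteness again, it extends over the smooth space obtained by adding curves of compact type.

In that space, separating twists are nullhomotopic. A bounding pair map is represented by a loop that moves the attaching point of one component of a nodal curve around the other component. The Jacobian is constant along such a loop, so the loop maps to a point of $\ZZ^\nu$. By Birman--Powell, $I_d$ maps trivially.
\end{proof}

\section{Pushing one side of a curve}\label{sec:local}

For the rest of the paper, $p$ is odd and $g\geq12$.

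\subsection{Setup}

Let $h$ be a trivial handle with complement $Z$, and let $b\subset h$ be an oriented nonseparating curve. Cutting along $b$ and capping its left side gives $Z$ with a collar attached. Pushing the cap around loops defines a subgroup of $\Mod(\Sigma)$ that is a central extension of $\Lambda=\pi_1(Z)$ by $\langle T_b\rangle$. It is normalized by $\Mod(Z)$, which acts on $\Lambda$ in the usual way.

Modulo $[b]$, the push along $\gamma$ fixes the classes of curves disjoint from $b$, and adds $\pm[\gamma]$ to the class of a curve crossing $b$ once. So the pushes lying in $\Gamma$ form the preimage $W_b$ of $\Lambda_0=\ker(f:\Lambda\to\Z/p)$.

\begin{proposition}\label{prop:local}
We have $W_b\cap\PP\subseteq\NN$.
\end{proposition}

Let $A=W_b/(W_b\cap\NN)\langle T_b\rangle$, a quotient of $\Lambda_0$. The group $\Gamma\cap\Mod(Z)$ acts on $A$. Since $\NN$ is normal in $\Gamma$, the subgroup $\NN\cap\Mod(Z)$ acts trivially. This will give us enough relations in $A$.

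Choose a free basis $a,d,x_1,y_1,\dots,x_{n-1},y_{n-1}$ of $\Lambda$ with boundary word
\[ [a,d][x_1,y_1]\cdots[x_{n-1},y_{n-1}],\]
such that $f(a)=1$ and $f$ vanishes on the other generators. Then $\Mod(Z)$ is the group of automorphisms of $\Lambda$ fixing this word. The loop $d$ is freely homotopic to a dual curve. The $x_i$ and $y_i$ generate the fundamental group of a subsurface $Y$ disjoint from that curve, and $\Mod(Y)$ fixes $a$ and $d$.

Up to a power of $T_b$, the push along $a$ is a difference of two disjoint twists about curves with $f\neq0$. Hence $a^p=1$ in $A$.

\subsection{Generators and relations}

\begin{lemma}\label{lem:Vk}
For $k\in\Z/p$, the map $\gamma\mapsto a^k\gamma a^{-k}$ induces a homomorphism $V_k:H_1(Y;\Z)\to A$. The images of the $V_k$ generate $A$, and for every primitive $u$ we have
\begin{equation}\label{eq:norm}
V_1(u)V_2(u)\cdots V_p(u)=1.
\end{equation}
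\end{lemma}

\begin{proof}
The Torelli group of $Y$ lies in $I_d\subseteq\NN$ and fixes $a$. So our map factors through the largest quotient of $\pi_1(Y)$ on which this Torelli group acts trivially. We check that this quotient is abelian. Put $c=[x_1,y_1]$. The Torelli group of $Y$ contains the automorphism that conjugates $x_1,y_1,x_2$ by $cx_2$, sends $y_2$ to $y_2c^{-1}$, and fixes the other generators. Hence in the quotient $c=1$, and $x_2$ commutes with $x_1$ and $y_1$. Applying elements of $\Mod(Y)$ that permute and rotate the handles, we see that all generators commute. Thus $V_k$ is defined, and it is $\Mod(Y)$-equivariant.

Next let $\varphi$ fix $x_i,y_i$ for $i\geq2$, and set
\[ \varphi(a)=ax_1,\quad \varphi(d)=x_1^{-1}dx_1,\quad \varphi(x_1)=x_1^{-1}dx_1d^{-1}x_1,\quad \varphi(y_1)=y_1x_1^{-1}d^{-1}x_1 .\]
This automorphism fixes $ada^{-1}$, $d^{-1}x_1$ and $y_1x_1^{-1}y_1^{-1}$, so it fixes the boundary word. It also preserves the conjugacy class of $d$ and acts trivially on $d^\perp/d$. Hence $\varphi\in I_d$, and $\varphi$ acts trivially on $A$.

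In $A$ we have $(ax_1)^ka^{-k}=V_1(x_1)\cdots V_k(x_1)$; call this element $w_k$. The relation $\varphi(a^p)=a^p$ says that $w_p=1$, and \eqref{eq:norm} follows by equivariance. The relation $\varphi(a^ky_1a^{-k})=a^ky_1a^{-k}$ says that
\[ w_k\,V_k(y_1-x_1)\,(a^kd^{-1}a^{-k})\,V_k(x_1)\,w_k^{-1}=V_k(y_1).\]
So $a^kda^{-k}$ lies in the subgroup generated by the images of the maps $V_j$. This finishes the proof, since $\Lambda_0$ is generated by $a^p$ and the conjugates of $d,x_i,y_i$ by $1,a,\dots,a^{p-1}$.
\end{proof}

\begin{lemma}\label{lem:heis}
The elements $V_k(u)$ and $V_l(w)$ commute when $\hat\imath(u,w)=0$. There are central elements $c_k\in A$, for $k\in\Z/p$, such that for all $i$
\[ [V_k(x_i),V_l(y_i)]=c_{l-k},\qquad c_0=1,\qquad c_{-k}=c_k,\qquad c_1c_2\cdots c_r=1 .\]
\end{lemma}

\begin{proof}
Let $\epsilon_i\in\Gamma\cap\Mod(Z)$ push the $i$th handle of $Y$ along $a$. Modulo the normal closure of $[x_i,y_i]$ in $\Lambda$, it conjugates $x_i$ and $y_i$ by $a$ and fixes the other generators. This normal closure dies in $A$ by Lemma~\ref{lem:Vk}. So $\epsilon_i$ sends $V_k(u)$ to $V_{k+1}(u)$ for $u\in\{x_i,y_i\}$, and fixes $V_k(u)$ for the other basis vectors $u$.

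The image of $V_0$ is abelian. Applying $\epsilon_1^k\epsilon_j^l$, we find that $V_k(x_1)$ commutes with $V_l(x_j)$ and $V_l(y_j)$ for $j\geq2$. Some element of $\Mod(Y)$ fixes the class $x_1$ and sends $x_2$ to $x_2+x_1$, so $V_k(x_1)$ also commutes with $V_l(x_1)$. Thus it commutes with $V_l(w)$ whenever $\hat\imath(x_1,w)=0$. The first assertion follows because $\Mod(Y)$ is transitive on primitive classes.

For $i\neq j$, three applications of the first assertion give
\[ [V_k(x_i),V_l(y_i)]=[V_k(x_i+x_j),V_l(y_i)]=[V_k(x_i+x_j),V_l(y_j)]=[V_k(x_j),V_l(y_j)].\]
The middle one uses $\hat\imath(x_i+x_j,y_i-y_j)=0$. So this commutator $c_{k,l}$ can be computed in any handle. It therefore commutes with all generators of $A$. For the same reason it is fixed by $\epsilon_1$, and by the mapping class supported on the first handle with $x_1\mapsto y_1$ and $y_1\mapsto-x_1$. The first gives $c_{k,l}=c_{k+1,l+1}$ and the second gives $c_{k,l}=c_{l,k}$. Put $c_k=c_{0,k}$. Then $c_0=1$ and $c_{-k}=c_k$.

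Let $z=c_1\cdots c_r$. Take the commutator of \eqref{eq:norm}, for $u=x_1$, with $V_0(y_1)$. This gives $z^2=1$. Next expand \eqref{eq:norm} for $u=x_1+y_1$, move the factors $V_k(y_1)$ to the right, and use \eqref{eq:norm} for $x_1$ and for $y_1$. This gives
\[ 1=\prod_{1\leq k<l\leq p}c_{l-k}^{-1}=z^{-p}.\]
Since $p$ is odd, $z=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemmas~\ref{lem:Vk} and~\ref{lem:heis}, every element of $A$ has the form
\begin{equation}\label{eq:normal}
V_1(u_1)\cdots V_{p-1}(u_{p-1})\,c_1^{m_1}\cdots c_{r-1}^{m_{r-1}}.
\end{equation}
Lift $W_b$ to $\tG$ so that it preserves a lift of $b$, and let $e\in H$ be the class of that lift. Then $W_b\cap\PP$ is the kernel of $\rho$ on $W_b$. The orthogonal complement of the plane carried by $h$ is $H'=H_1(Y;\Z)\otimes R$.

We fix signs by replacing $e$ with $-e$ and $\zeta$ with $\zeta^{-1}$ if necessary. A push representing $V_0(u)$ lies in $S_d$. It acts as an Eichler transformation with vector $u$: it fixes $e$ and sends $w\in H'$ to $w+\langle w,u\rangle e$. By Lemma~\ref{lem:push}, the lift of $\epsilon_i$ fixing $e$ acts by $\zeta$ on the $i$th plane of $H'$ and trivially on the complement. Hence $V_k(u)$ is represented by an Eichler transformation with vector $\zeta^ku$.

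The commutator of Eichler transformations with vectors $v$ and $v'$ is the transvection $w\mapsto w+\lambda\langle w,e\rangle e$ with $\lambda=\pm(\langle v,v'\rangle-\langle v',v\rangle)$. So $c_k$ is represented by the transvection with $\lambda=\pm(\zeta^k+\zeta^{-k})$. The twist $T_b$ acts as the transvection with $\lambda=\pm1$.

Now write the image of an element of $W_b\cap\PP$ in the form \eqref{eq:normal}. Its action on $H'$ gives $\sum\zeta^ku_k=0$, so all $u_k$ vanish. The numbers $1$ and $\zeta^k+\zeta^{-k}$, for $1\leq k<r$, are linearly independent over $\Z$, so all $m_k$ vanish. The element therefore lies in $\NN\langle T_b\rangle$. Since $\rho(T_b)$ has infinite order, it lies in $\NN$.
\end{proof}

\section{The proof of the Main Proposition}\label{sec:main}

\p{Generators for \boldmath$\Gamma$}
A nonseparating curve with $f=0$ is either dual or contained in a trivial handle. In both cases its twist lies in some $S_d$.

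\begin{lemma}\label{lem:gens}
\begin{enumerate}\setlength{\itemsep}{0ex}
\item A separating twist lies in the subgroup generated by twists about nonseparating curves with $f=0$.
\item The Torelli group $\II$ is generated by separating twists and the groups $D_h$, for $h$ a trivial handle.
\item The group $\Gamma$ is generated by twists about nonseparating curves with $f=0$, the basic elements of type (i), and the groups $D_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A separating curve $c$ has a side of genus at least $2$. That side contains disjoint, homologically independent curves $u$ and $v$ with $f=0$. Apply the lantern relation to a four-holed sphere on that side having $c,u,v$ among its boundary curves. The six curves other than $c$ are nonseparating and have $f=0$.

(2) By Johnson \cite{Johnson1,Johnson2}, the quotient of $\II$ by the separating twists is a quotient of $\wedge^3H_1(\Sigma;\Z)$, and the push of a handle with symplectic basis $u,v$ along a class $w$ maps to $\pm u\wedge v\wedge w$. So we must show that these elements span, where $f(u)=f(v)=0$, $\hat\imath(u,v)=\pm1$, and $w$ is orthogonal to $u$ and $v$.

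Take a symplectic basis on which $f$ is nonzero only once. Any three basis vectors include one, $u$, such that $f$ vanishes on $u$ and on its partner $v$. If $v$ is among the three, we are done. Otherwise call the other two $s$ and $s'$, with $f(s)=0$. For suitable $k\in\Z$, the class $s'+ku$ is orthogonal to $u$ and to $v+s$. Then
\[ u\wedge s\wedge s'=u\wedge(v+s)\wedge(s'+ku)-u\wedge v\wedge s' .\]

(3) By (1) and (2), the subgroup in question contains $\II$. It contains the $p$th power of every nonseparating twist, so by Mennicke \cite{Mennicke} it contains the level $p$ subgroup of $\Mod(\Sigma)$. It also contains $S_d$, which surjects onto the stabilizer of $f$ in $\Sp_{2g}(\Z/p)$.
\end{proof}

\p{Stabilizers are central}
For a trivial handle $h$ with complement $Z$, put $\PP_h=\PP\cap\Mod(Z)$.

\begin{lemma}\label{lem:connected}
The graph whose vertices are the trivial handles, with edges for disjointness, is connected.
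\end{lemma}

\begin{proof}
We first use the method of \cite{PutmanNote} on the analogous graph of all genus $2$ subsurfaces with one boundary component. The group $\Mod(\Sigma)$ is transitive on its vertices. A standard vertex is fixed by all Lickorish generators but one. The remaining generator moves it within a subsurface of genus $3$, so the vertex and its image have a common neighbor. Hence that graph is connected. Each of its vertices contains a trivial handle, and each trivial handle lies in one of its vertices. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:central}
For every trivial handle $h$, the image of $\PP_h$ in $\Gamma/\NN$ is central.
\end{lemma}

\begin{proof}
Let $E_h$ be generated by $\NN$, $\Mod(h)$, $D_h$, and the groups $W_b$ for $b\subset h$. The group $\PP_h$ commutes with $\Mod(h)$. It normalizes $D_h$ and preserves the map $D_h\to\Z/p$, so $[\PP_h,D_h]\subseteq\NN$ by Lemma~\ref{lem:push}. It normalizes $W_b$, so $[\PP_h,W_b]\subseteq W_b\cap\PP\subseteq\NN$ by Proposition~\ref{prop:local}. It therefore suffices to show that $E_h=\Gamma$.

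Let $h'$ be a trivial handle disjoint from $h$, and let $d$ be a dual curve disjoint from both. The group $S_d/I_d=\Sp_{2n}(\Z)$ is generated by the image of $\Mod(h)$ and the Eichler transformations coming from $W_b\cap S_d$. By Lemma~\ref{lem:Id}, we get $S_d\subseteq E_h$. Some $w\in S_d$ takes $h$ to $h'$, so $E_{h'}=wE_hw^{-1}=E_h$. By Lemma~\ref{lem:connected}, the group $E_h$ does not depend on $h$. It therefore contains all the generators in Lemma~\ref{lem:gens}(3).
\end{proof}

\p{The complex of hyperbolic pairs}
A \emph{hyperbolic pair} in $H$ is a pair $(v,w)$ of isotropic vectors with $\langle v,w\rangle=1$. Let $\YY$ be the simplicial complex whose simplices are the sets of mutually orthogonal hyperbolic pairs.

The element $\lambda=\zeta/(\zeta+\zeta^{-1})$ of $R$ satisfies $\lambda+\overline\lambda=1$, so there is only one form parameter on $R$. The unitary stable rank of $R$ is at most $3$, and we have $n\geq11$. The following is thus a special case of the results of Mirzaii and van der Kallen \cite{MvdK}.

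\begin{theorem}\label{thm:mvdk}
The complex $\YY$ is simply connected, and $U$ is transitive on its ordered $k$-simplices for $k\leq2$. The map from $U$ to the stable unitary group $U_\infty$ is an isomorphism on $H_1$ and $H_2$.
\end{theorem}

They work with the poset of ordered sequences. A total order on the vertices exhibits the poset of simplices of $\YY$ as a retract of it.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The groups $\PP_h$ are all conjugate. By Lemma~\ref{lem:central}, the group $\PP_0=\NN\PP_h$ is therefore independent of $h$, normal in $\Gamma$, and central modulo $\NN$. We show that $\PP_0=\PP$.

Define a complex $\XX$ as follows. A vertex is a geometric symplectic basis of one component of the preimage in $\tS$ of a trivial handle. Vertices span a simplex if their handles in $\Sigma$ are pairwise disjoint. By Lemma~\ref{lem:connected}, $\XX$ is connected. Taking classes in $H$ gives a $\tG$-equivariant map $\XX\to\YY$.

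For $k\leq2$, the group $\tG$ is transitive on ordered $k$-simplices of $\XX$: we first match the handles in $\Sigma$, and then change the chosen lifts by pushing handles. For $k\leq1$, the stabilizer of such a simplex surjects onto the stabilizer in $U$ of its image. Indeed, the latter is the isometry group of the orthogonal complement of $k+1$ planes. That complement is carried by a subsurface of genus $g-k-1$, with one boundary component, which misses the handles. We apply Theorem~\ref{thm:looijenga} to this subsurface capped by a disk; its deck transformations are realized by pushing the disk.

Together with Theorem~\ref{thm:mvdk}, these facts show that $\XX^{(1)}/\PP\to\YY^{(1)}$ is an isomorphism of graphs, and that every triangle of $\YY$ lifts to $\XX$. The stabilizer in $\PP$ of a vertex of $\XX$ is contained in some $\PP_h$. Hence $\XX^{(1)}/\PP_0\to\YY^{(1)}$ is a connected regular cover with deck group $\PP/\PP_0$, and the boundary of each triangle lifts to a loop. These boundaries normally generate $\pi_1(\YY^{(1)})$ because $\YY$ is simply connected. So the cover is trivial.
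\end{proof}

\section{The computation of the index}\label{sec:index}

\subsection{Setup}

Let $\QQ=\tG/\NN$. Since $\ker\rho$ injects into $\Gamma$, Proposition~\ref{prop:main} says that $\QQ\to U$ is a central extension with kernel $\PP/\NN$. For $1\leq j\leq r$, the curves $a$ with $f(a)=\pm j$ form one $\Gamma$-orbit. Let $\tau_j$ be the class of $T_a^p$ in $\NN/[\tG,\NN]$.

\begin{lemma}\label{lem:H1}
The determinant gives isomorphisms $H_1(\QQ)\cong H_1(U)\cong\langle\zeta\rangle$. If $\sum m_jj^2\equiv0\pmod p$, then $\sum m_j\tau_j$ maps to zero in $H_1(\tG)$.
\end{lemma}

\begin{proof}
Let $G\subseteq H_1(\tG)$ be the image of the preimage of $\II$. The lifted groups $S_d$ are perfect, so they die in $H_1(\tG)$. By Lemmas~\ref{lem:push} and~\ref{lem:gens}, $G$ is generated by $t$ and the elements $\delta_h$. The $\delta_h$ all have the same class, and its order divides $p$.

Cut $\Sigma$ into $n$ two-holed tori along homologous curves with $f=1$, and choose a trivial handle in each. The product of the $n$ corresponding elements $\delta_h$ is $t$. Since $\det\rho(\delta_h)=\zeta^2$, the determinant maps $G$ isomorphically to $\langle\zeta\rangle$. By Lemma~\ref{lem:gens}(3), $G$ surjects onto $H_1(\QQ)$. This proves the first statement.

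The quotient $H_1(\tG)/G$ is the abelianization of the stabilizer of $f$ in $\Sp_{2g}(\Z)$. The abelianization of the level $p$ subgroup of $\Sp_{2g}(\Z)$ is $\mathrm{Sym}^2H_1(\Sigma;\Z/p)$, with the $p$th power of the transvection along $v$ mapping to $v^2$ \cite{Sato}. A quadratic form invariant under all transvections along $\ker f$ is a multiple of $f^2$. So the coinvariants under the stabilizer of $f$ are $\Z/p$, via $v^2\mapsto f(v)^2$. Thus $\sum m_j\tau_j$ maps into $G$. It has determinant $1$, so it maps to zero.
\end{proof}

The five-term exact sequence of the central extension now gives
\begin{equation}\label{eq:coker}
\PP/\NN\;\cong\;\operatorname{coker}\bigl(H_2(\QQ)\to H_2(U)\bigr).
\end{equation}
We compute the target of this map and then its image.

\subsection{The second homology of the unitary group}

Represent a class in $H_2(U)$ by a local system $V$ on a closed oriented surface $B$. For $1\leq l\leq r$, let $V_l$ be its complexification along $\zeta\mapsto e^{2\pi il/p}$, and let $\sigma_l$ be the signature of the cup product form on $H^1(B;V_l)$. Following Meyer \cite{Meyer}, this defines a homomorphism $\sigma:H_2(U)\to\Z^r$.

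By Theorem~\ref{thm:mvdk} and Lemma~\ref{lem:H1}, the infinite loop space $BU_\infty^+$ has cyclic fundamental group, so $H_2(U)\half=\pi_2(BU_\infty^+)\half$. Forgetting the form gives a homomorphism
\[ \kappa:H_2(U)\half\to K_2(R)\half\subseteq H_2(\GL(R))\half .\]

We use the following theorem of Karoubi \cite{Karoubi}. It applies because of the element $\lambda$ above; see also \cite{Calmes}.

\begin{theorem}\label{thm:karoubi}
After inverting $2$, the forgetful map takes the image of the hyperbolic map $K_2(R)\to\pi_2(BU_\infty^+)$ isomorphically to the part of $K_2(R)$ fixed by duality. Also after inverting $2$, the cokernel of the hyperbolic map is isomorphic to the Witt group of unimodular Hermitian forms over $R$.
\end{theorem}

\begin{proposition}\label{prop:H2U}
The image of $\sigma$ contains $16\Z^r$, and $(\kappa,\sigma)$ is an isomorphism
\[ H_2(U)\half\longrightarrow K_2(\OO)\half\oplus\Z\half^r .\]
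\end{proposition}

\begin{proof}
There is a class in $H_2(\Sp_{2n}(\Z))$ of signature $4$ \cite{Meyer}. Its image in $H_2(U)$ has $\sigma=(4,\dots,4)$. Given $l$, choose $\alpha\in F$ that is negative at the $l$th real place only. The Hermitian form $\langle\alpha,\alpha\rangle$ over $\Q(\zeta)$ has determinant a norm. It is therefore isometric to $\langle1,1\rangle$ at every finite place, and so it contains a unimodular lattice. Tensoring with this lattice, and adding a complement with trivial action, gives a map $\Sp_{2n}(\Z)\to U_\infty$. The resulting class has $\sigma_l=-8$ and all other signatures equal to $8$. This proves the first statement.

The group $K_2(R)$ embeds in $K_2(\Q(\zeta))$. There duality sends $\{x,y\}$ to $\{\overline x^{-1},\overline y^{-1}\}=\{\overline x,\overline y\}$. By transfer, the fixed part of $K_2(R)\half$ is $K_2(\OO)\half$, and $\kappa$ takes values in it.

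The Witt group of $R$ embeds in that of $\Q(\zeta)$, which has rank $r$ and only $2$-primary torsion \cite{Scharlau}. So the cokernel in Theorem~\ref{thm:karoubi} is torsion-free of rank at most $r$. Signatures vanish on hyperbolic classes, and hence $\sigma$ maps this cokernel onto $\Z\half^r$. It must do so isomorphically. The second statement follows.
\end{proof}

\subsection{The classes that come from \boldmath$\QQ$}

We also write $\kappa$ and $\sigma$ for their compositions with $H_2(\QQ)\to H_2(U)$. There is an exact sequence
\[ H_2(\tG)\longrightarrow H_2(\QQ)\stackrel{\partial}{\longrightarrow}\NN/[\tG,\NN]\longrightarrow H_1(\tG).\]

\begin{lemma}\label{lem:bundles}
On the image of $H_2(\tG)$, the map $\kappa$ vanishes and $\sigma$ takes values in the constant vectors.
\end{lemma}

\begin{proof}
A class in $H_2(\tG)$ is represented by a smooth $\Sigma$-bundle $E\to B$, together with a $\Z/p$-cover of $E$ that restricts to $\tS$ on each fiber. Up to an overall sign, $\sigma_l$ is the signature of the cover on the $e^{2\pi il/p}$-eigenspace of $t$ \cite{Meyer}. The action is free, so the $G$-signature theorem \cite{AtiyahSinger} shows that this does not depend on $l$.

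The cover also defines a rank one local system of $R[1/p]$-modules on $E$. Its fiberwise homology is $H[1/p]$, concentrated in degree $1$. We apply the index theorem of Dwyer--Weiss--Williams \cite{DWW}. For a smooth bundle with projective fiberwise homology, it says that the map from $B$ to $K$-theory given by the alternating sum of the homology groups is the Becker--Gottlieb transfer of the class of the local system. Here this map $B\to K(R[1/p])$ thus factors through the free infinite loop space $Q(B(\Z/p)_+)$.

Each component of that space has $\pi_1=\Z/2p$ and $\pi_2=\Z/2$, so its second homology vanishes after inverting $2$. Since $K_2(R)\to K_2(R[1/p])$ is injective, $\kappa$ vanishes.
\end{proof}

\begin{lemma}\label{lem:twistclasses}
If $z\in H_2(\QQ)$ and $\partial z=\sum m_j\tau_j$, then $\kappa(z)=0$ and
\[ \sigma(z)\equiv\pm4\sum m_j\theta_j\pmod{\Q(1,\dots,1)},\]
with a sign independent of $z$.
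\end{lemma}

\begin{proof}
Choose an orientation-reversing homeomorphism $\iota$ of $\Sigma$ preserving $f$. Conjugation by a lift of $\iota$ preserves $\tG$ and $\NN$, and sends each $\tau_j$ to $-\tau_j$. Hence $z+\iota z$ comes from $H_2(\tG)$. The lift acts $R$-linearly on $H$, so it induces an inner automorphism of $\GL(R)$, and $\kappa(\iota z)=\kappa(z)$. Lemma~\ref{lem:bundles} gives $2\kappa(z)=0$, and therefore $\kappa(z)=0$.

For the signature, let $f(a)=j$ and let $\widetilde a$ be the connected preimage of $a$. The element $T_a^p$ corresponds to $T_{\widetilde a}\in\tG$. By Lemma~\ref{lem:H1}, $T_{\widetilde a}^p$ is a product of commutators in $\tG$. This relation defines a class $z_j\in H_2(\QQ)$ with $\partial z_j=p\tau_j$. Since $pz-\sum m_jz_j$ comes from $H_2(\tG)$, it suffices to prove the formula for $z_j$.

The relation also defines a Lefschetz fibration $M\to B$ with fiber $\tS$, with $p$ singular fibers, and with a fiberwise action of $t$. The fixed points of $t$ are the $p$ nodes. The deck transformation $t^j$ rotates $\widetilde a$ through $1/p$ of a turn. So $t$ acts at each node with rotation angles $\pm2\pi s/p$, where $sj\equiv1\pmod p$. By the $G$-signature theorem, the signature of $M$ on the $e^{2\pi il/p}$-eigenspace is
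\[ \frac1p\operatorname{sign}(M)+\sum_{k=1}^{p-1}e^{-2\pi ikl/p}\cot^2\frac{\pi ks}{p}.\]
Now use $\cot^2=\csc^2-1$ and the classical identity
\[ \sum_{k=1}^{p-1}e^{2\pi ikm/p}\csc^2\frac{\pi k}{p}=\frac{p^2-1}{3}-2m(p-m)\qquad(0\leq m\leq p).\]
The signature becomes $-4p\,\theta_j(l)$ plus a constant independent of $l$.

The singular fibers are irreducible, so their neighborhoods have zero intersection form. By Novikov additivity and Meyer's theorem for the remaining bundle, the eigenspace signature of $M$ is $\pm\sigma_l(z_j)$.
\end{proof}

\begin{proposition}\label{prop:image}
The map $\kappa$ vanishes on $H_2(\QQ)$. The group $\sigma(H_2(\QQ))$ contains $(4,\dots,4)$, and its image in $L$ is $4J$.
\end{proposition}

\begin{proof}
Consider first the classes coming from $H_2(S_d/I_d)=H_2(\Sp_{2n}(\Z))$. Their local systems are defined over $\Z$. So $\sigma$ is constant on them, and $\kappa$ vanishes because $H_2(\GL(\Z))$ is a $2$-group. The value $(4,\dots,4)$ occurs. Since $S_d$ is perfect, $\partial$ maps these classes onto the image of $I_d$ in $\NN/[\tG,\NN]$.

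That group is generated by the images of the $I_d$ and by the $\tau_j$. Modulo the classes just considered, every $z\in H_2(\QQ)$ is therefore as in Lemma~\ref{lem:twistclasses}. This proves that $\kappa=0$.

By Lemma~\ref{lem:H1}, every tuple $(m_j)$ with $\sum m_jj^2\equiv0\pmod p$ occurs, so the image in $L$ contains $4J$. Conversely, $\sigma(z)$ is integral, and so $(\sum m_jj^2)\,l^2$ is independent of $l$ modulo $p$. For $p\geq5$ this forces $\sum m_jj^2\equiv0$. For $p=3$ we have $L=0$.
\end{proof}

\subsection{Completing the proofs of Theorems~\ref{thm:odd} and~\ref{thm:fails}}

\begin{lemma}\label{lem:order}
For $p\geq5$ we have
\[ |C_p|=p\prod_{\psi}\frac{|L(-1,\psi)|}{2}=\frac{12p\,|\zeta_F(-1)|}{2^{r-1}},\]
where $\psi$ runs over the nontrivial even Dirichlet characters modulo $p$, and $\zeta_F$ is the Dedekind zeta function of $F$.
\end{lemma}

\begin{proof}
The vector $\sum_j\theta_j$ is constant, and $\sum_{j=1}^rj^2\equiv0\pmod p$. So $(m_j)\mapsto\sum m_j\theta_j$ induces a map $L\to L\otimes\Q$, and $J$ is the image of a subgroup of index $p$. Identify $\{1,\dots,r\}$ with $(\Z/p)^\times/\{\pm1\}$. By the group determinant formula, the determinant of this map is, up to sign, the product over $\psi$ of
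\[ \sum_{l=1}^r\theta_1(l)\psi(l)=-\tfrac14B_{2,\psi}=\tfrac12L(-1,\psi).\]
The second equality in the lemma holds because $\zeta_F(-1)=-\frac1{12}\prod_\psi L(-1,\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
The isomorphism follows from \eqref{eq:coker} and Propositions~\ref{prop:H2U} and~\ref{prop:image}. The group $H_2(U)$ is finitely generated because $U$ is arithmetic, and $K_2(\OO)\oplus C_p$ is finite. Hence $\PP/\NN$ is finite.

For $p\geq5$, the Birch--Tate formula for $F$ reads $|K_2(\OO)|=24p\,|\zeta_F(-1)|$. Its odd part is a theorem of Mazur--Wiles \cite{MazurWiles}. By Lemma~\ref{lem:order}, the orders of $C_p$ and $K_2(\OO)$ agree up to a power of $2$. The same holds for $p=3$, where $C_3=0$ and $K_2(\Z)=\Z/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fails}]
Suppose that $\NN=\PP$. Then $H_2(\QQ)\to H_2(U)$ is onto. Propositions~\ref{prop:H2U} and~\ref{prop:image} give $16L\subseteq4J$, so $C_p$ has exponent dividing $4$. In particular $|C_p|\leq4^{r-1}$.

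The functional equation and the Euler product give
\[ |L(-1,\psi)|=\frac{p^{3/2}}{2\pi^2}\,|L(2,\overline\psi)|\geq\frac{p^{3/2}}{2\pi^2}\cdot\frac{\pi^2}{15}=\frac{p^{3/2}}{30}.\]
For $p\geq41$ this exceeds $8$, and Lemma~\ref{lem:order} gives $|C_p|>4^{r-1}$, a contradiction.

For the remaining primes we exhibit odd torsion in $C_p$. The coordinates of each $\theta_j$ sum to $(p^2-1)/24$. So summing coordinates maps $C_p$ onto a cyclic group of order $\gcd(r,(p^2-1)/24)$. For $p=11,19,23,29,31,37$, this order is $5,3,11,7,5,3$, respectively. Finally, Lemma~\ref{lem:order} gives $|C_{13}|=19$ and $|C_{17}|=8\cdot73$.
\end{proof}

\end{document}
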